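\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\newtheorem{remas}[theo]{Remarks}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbf P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\one}{\mathbf 1}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\Gal}{\operatorname{Gal}}

\begin{document}

\title[Growth of the rank]{Friable points and growth of the rank of the Mordell--Weil group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a nonzero abelian variety over a number field $k$. N\'eron's generic point method shows that $A$ reaches rank $r$ over an extension of degree exponential in $r$. We prove that degree $\exp((\log r)^{O(1)})$ suffices if $A$ has dimension at most $3$, or is a quotient of the Jacobian of a nilpotent Galois cover of the line, for instance of a hyperelliptic curve. For every elliptic curve over $k$ and every large $s$, some multiquadratic extension of degree $2^s$ gives rank at least $\exp(s^{1/14})$; the bound of Billing and N\'eron is $s$. The idea is to specialize at many points whose differences with the branch points involve very few primes in all.
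\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a number field and $A$ a nonzero abelian variety over $k$. How large can one make the rank of $A(L)$, for $L/k$ an extension of degree at most $n$?

By specializing $r$ independent generic points, N\'eron \cite{N} obtained rank $r$ over a compositum of $r$ extensions of bounded degree. Billing had done this for elliptic curves, with a multiquadratic extension of degree $2^r$. Colliot-Th\'el\`ene revisits both results in his paper on rank jumps \cite[Cor.~5.2, 5.3]{CT}. They give a rank $\gg\log n$. In the other direction, Honda \cite{Ho} conjectured the upper bound $O_A(n)$.

For quotients of modular Jacobians, Hecke correspondences and Heegner points give much more than a logarithm. These tools are not available for an elliptic curve over an arbitrary number field, nor for a typical Jacobian of genus $2$ over $\Q$. Our main result, Theorem \ref{main}, goes far beyond the logarithm without any modularity. It has the following consequence.

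\begin{theo}\label{A}
Let $A$ be a nonzero abelian variety over a number field $k$. Assume one of the following.

(a) The dimension of $A$ is at most $3$.

(b) Over $\bar k$, the variety $A$ is a quotient of the Jacobian of a Galois cover of $\PP^1$ with nilpotent group.

Then there is $\kappa>0$ such that, for every large $n$, some extension $L/k$ of degree at most $n$ satisfies
$$\rk A(L)\ge \exp\big((\log n)^{\kappa}\big).$$
\end{theo}

Thus rank $r$ is reached in degree quasi-polynomial in $r$. Case (a) includes the Jacobians of all smooth plane quartics. Case (b) includes those of all curves $y^e=P(x)$ of positive genus.

For elliptic curves we can keep the exact form of Billing's statement, with an absolute exponent.

\begin{theo}\label{B}
Let $E$ be an elliptic curve over a number field $k$, and let $0<\kappa<1/13$. For every large integer $s$ there is a multiquadratic extension $L/k$ of degree $2^s$ with
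$$\rk E(L)\ge\exp(s^\kappa).$$
If $E[2]\subset E(k)$, this holds for all $0<\kappa<2-\sqrt3$.
\end{theo}

For example, if $\lambda\ne0,1$ is any algebraic number, the curve $y^2=x(x-1)(x-\lambda)$ has rank at least $\exp(s^{1/4})$ over some multiquadratic extension of $\Q(\lambda)$ of degree $2^s$, for all large $s$.

To explain the proof, take a curve $y^2=\prod(t-a_i)$ with $a_i\in k$. N\'eron chooses values of $t$ whose fibres are linearly disjoint, so that each new point doubles the degree. We look instead for fibres with very many relations. If all the $t-a_i$ are $S$-units, the fibre over $t$ splits in a field of degree $2^{\#S+O(1)}$ which does not depend on $t$. Points belonging to distinct characters are nevertheless independent. Theorem \ref{friable} supplies a set $S$ with at most $s$ primes and $\exp(s^\kappa)$ such values of $t$, however many $a_i$ there are.

The proof of that theorem draws on the following ideas (see Remarks \ref{earlier}).

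$\bullet$ Fixing small cofactors of friable numbers by the pigeonhole principle, after Erd\H os, Stewart and Tijdeman \cite{EST} and Konyagin and Soundararajan \cite{KS}.

$\bullet$ Gowers' analysis of the Fourier coefficients of multiplicative derivatives \cite{G}.

$\bullet$ Degree lowering, after Peluse and Prendiville \cite{PP}, and concatenation, after Tao and Ziegler \cite{TZ}.

The method has limits. It does not give a power of $n$, so for elliptic curves over $\Q$ it is weaker than the Heegner point method. It does not treat an arbitrary abelian variety of dimension at least $4$. Nor does it decide whether ranks are bounded in fixed degree.

\section{Background}\label{background}

Let $d=[k:\Q]$, let $\OO$ be the ring of integers of $k$, and put $Nc=\#(\OO/c\OO)$ for $c\ne0$. Fix a $\Z$-basis of $\OO$. Let $|x|$ be the resulting sup norm on $k\otimes\R$, and let $B(T)=\{x\in\OO:|x|\le T\}$. For $\xi$ in the torus $\widehat\OO=\operatorname{Hom}(\OO,\R/\Z)=(\R/\Z)^d$, let $\|\xi\|$ be the sup distance to $0$. The ring $\OO$ acts on this torus by $(c\xi)(x)=\xi(cx)$, and $\|c\xi\|\ll|c|\,\|\xi\|$. We write $\xi x$ for $\xi(x)$, $e(z)$ for $\exp(2\pi iz)$, and $\E$ for an average.

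There are two parameters: a fixed $\varepsilon\in(0,1/2)$, and $T\to\infty$. We put
$$Y=(\log T)^{1/\varepsilon}.$$
The meaning of ``large $T$'' and of $o(1)$ may depend on $\varepsilon$. We write $X\lesssim X'$ if $X\le T^{K\varepsilon}X'$ for large $T$, with a constant $K$ \emph{independent of $\varepsilon$} and of the elements being varied. The constant in a conclusion may depend on those in the hypotheses. Only finitely many such constants will occur, and in \S\S\ref{values}--\ref{growth} we take $\varepsilon$ small in terms of them.

\medskip

Call $c\in\OO\setminus\{0\}$ \emph{balanced} if $|\sigma c|=(Nc)^{1/d}T^{o(1)}$ for every complex embedding $\sigma$. Multiplication by such a $c$, and its transpose, multiply all lengths in $\R^d$ by $|c|T^{o(1)}$, and $Nc=|c|^dT^{o(1)}$. Recall also the divisor bound: a nonzero element of $B(T^{O(1)})$ has $T^{o(1)}$ ideal divisors.

A \emph{stock} is a set $\cP$ of $\gg Y/\log Y$ generators $\pi$ of distinct principal prime ideals, with $Y/2<N\pi\le Y$ and $|\sigma\pi|\asymp Y^{1/d}$ for all $\sigma$. Stocks are \emph{disjoint} if they share no prime ideal. By Chebotarev's theorem and the unit theorem, any fixed number of disjoint stocks exist for large $T$. We may require their primes to split completely in a given finite extension of $k$.

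For fixed $\beta>0$, let $\cC(\cP,\beta)$ be the set of products of $j=\lfloor d\beta\log T/\log Y\rfloor$ distinct elements of $\cP$. Divisors and greatest common divisors of such products are always taken to be subproducts.

\begin{lem}\label{stock}
Let $\cC=\cC(\cP,\beta)$, with the uniform probability measure.

(i) Any product of $O(\log T/\log Y)$ elements of stocks is balanced. For $c\in\cC$ we have $|c|=T^{\beta+o(1)}$, and $\#\cC\ge T^{d\beta(1-\varepsilon)-o(1)}$.

(ii) A given $q$ divides $c\in\cC$ with probability at most $(Nq)^{2\varepsilon-1}$.

(iii) If $\varepsilon<1/4$ and $X\ge1$, the gcd of two independent elements of $\cC$ has norm greater than $X$ with probability at most $X^{-1/2}$.
\end{lem}

\begin{proof}
We have $j=o(\log T)$, $Y=T^{o(1)}$ and $j/\#\cP\ll Y^{\varepsilon-1}$. Together with $\#\cC\ge(\#\cP/j)^j$, this gives (i). The probability that $w$ given primes divide $c$ is at most $(j/\#\cP)^w$, whence (ii). The probability that two elements share at least $w$ primes is at most $(j^2/\#\cP)^w\le Y^{-w/2}$, whence (iii).
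\end{proof}

Let $\Lambda$ be a finite abelian group and $f:\Lambda\to\R$. Put $\Delta_hf(x)=f(x)f(x+h)$, and $\Delta_h=\Delta_{h_1}\cdots\Delta_{h_r}$ for $h\in\Lambda^r$. The Gowers norms are defined by $\|f\|_{U^r}^{2^r}=\E_{x\in\Lambda,h\in\Lambda^r}\Delta_hf(x)$. If $|f|\le1$, Parseval's identity gives
\begin{equation}\label{U2}
\|f\|_{U^2}^2\le\max_{\xi\in\widehat\Lambda}|\E_xf(x)e(\xi x)|.
\end{equation}
Let $W,b_1,\dots,b_r$ be complex functions on a product of $r$ finite sets, with $|b_l|\le1$ and $b_l$ independent of the $l$-th variable. Then $r$ applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{box}
\Big|\E_zW(z)\prod_lb_l(z)\Big|^{2^r}\le\E_{z^0,z^1}\prod_{\eta\in\{0,1\}^r}W_\eta(z^\eta).
\end{equation}
Here $z^\eta=(z_l^{\eta_l})_l$, and $W_\eta$ is $W$ or $\overline W$ according as $|\eta|=\sum\eta_l$ is even or odd. In particular
\begin{equation}\label{vN}
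\Big|\E_{z\in\Lambda^r}f(z_1+\dots+z_r)\prod_lb_l(z)\Big|\le\|f\|_{U^r}.
\end{equation}

A map $\varphi$ from a subset of an abelian group to an abelian group is a \emph{Freiman homomorphism of order $M$} if $\sum_{i=1}^M\varphi(h_i)$ depends only on $\sum_{i=1}^Mh_i$. The next lemma is due to Gowers \cite[\S\S6--7]{G}; see \cite{GT} for general groups. We recall the proof.

\begin{lem}\label{freiman}
Let $0<\alpha\le1/2$ and $g:\Lambda\to[-1,1]$. Let $H\subset\Lambda$ have density at least $\alpha$, and let $\varphi:H\to\widehat\Lambda$ satisfy $|\E_x\Delta_hg(x)e(\varphi(h)x)|\ge\alpha$ for $h\in H$. Then $\varphi$ is a Freiman homomorphism of order $M$ on a subset of $H$ of density at least $\alpha^{O_M(1)}$.
\end{lem}

\begin{proof}
Put $W_y(h)=\one_H(h)e(\varphi(h)y)$. Squaring the hypothesis gives
$$\alpha^3\le\E_{y,x,x'}\,\Delta_yg(x)\,\Delta_yg(x')\,W_y(x'-x).$$
Apply \eqref{box} in $(x,x')$ and average over $y$. We find that the graph $\Gamma$ of $\varphi$ contains at least $\alpha^{12}(\#\Lambda)^3$ solutions of $z_1+z_2=z_3+z_4$. By the Balog--Szemer\'edi--Gowers theorem and the Pl\"unnecke--Ruzsa inequalities \cite[Ch.~2 and 6]{TV}, there is $\Gamma'\subset\Gamma$ with
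$$\#\Gamma'\ge\alpha^{O(1)}\#\Lambda,\qquad\#\big((M+1)\Gamma'-M\Gamma'\big)\le\alpha^{-O_M(1)}\#\Gamma'.$$
Let $\Xi$ be the set of $\xi$ with $(0,\xi)\in M\Gamma'-M\Gamma'$. The translates $\Gamma'+(0,\xi)$ are disjoint, so $\#\Xi\le\alpha^{-O_M(1)}$.

For $\xi\ne0$, at least a third of the $x\in\Lambda$ satisfy $\|\xi x\|\ge1/4$. Hence there are $O_M(\log(1/\alpha))$ points $x$ such that each nonzero $\xi\in\Xi$ satisfies this at one of them. By the pigeonhole principle, a proportion $\alpha^{O_M(1)}$ of $\Gamma'$ has $\varphi(h)x$ in a fixed arc of length $1/(5M)$ for each of these $x$. This subset has the required property.
\end{proof}

\section{Friable values of linear forms}\label{values}

Let $m\ge3$, and let $a_1=0,a_2,\dots,a_{m-1}$ be distinct elements of $\OO$. Put
$$L_i(u,v)=u-a_iv\quad(i<m),\qquad L_m(u,v)=v,$$
$$\delta=\frac1{4m},\qquad J=4m(m+2),\qquad\theta=\frac{1-\delta}J<\frac\delta{m+2}.$$
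Choose $mJ$ disjoint stocks $\cP_{i,l}$. Let $\cC^{(i)}$ be the product set $\prod_{l=1}^J\cC(\cP_{i,l},\theta)$. Its elements have norm $T^{d(1-\delta)+o(1)}$.

\begin{theo}\label{friable}
Let $\varepsilon$ be small enough in terms of $k$ and the $a_i$. For all large $T$ there are nonzero $\gamma_1,\dots,\gamma_m\in\OO$, with $N(\gamma_1\cdots\gamma_m)\le T^{d/4+o(1)}$, and at least $T$ pairs $(u,v)\in\OO^2$ such that
$$L_i(u,v)\in\gamma_i\,\cC^{(i)}\qquad(1\le i\le m).$$
\end{theo}

Until the proof of this theorem we fix $i$ and drop it from the notation. Thus $\cC=\cC_1\cdots\cC_J$, with $\cC_l=\cC(\cP_{i,l},\theta)$.

Let $1\le r\le m-3$. A subset of $B(2T)^r$ is \emph{dense} if it has $\gtrsim T^{dr}$ elements. Let $\Omega\subset B(2T)^r$ and $\varphi:\Omega\to\widehat\OO$. The \emph{box} with corner $x\in\OO^r$ and sides $s\in\OO^r$ is the family of points $x^\eta=(x_l+\eta_ls_l)_l$, for $\eta\in\{0,1\}^r$. Sides may be zero. For a box in $\Omega$ we put
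$$\partial\varphi=\sum_\eta(-1)^{|\eta|}\varphi(x^\eta).$$
Let $b$ divide an element of $\cC$, and put $T_b=T/|b|$, so that $T_b\ge T^{\delta-o(1)}$. We say that $\Omega'\subset\Omega$ is \emph{$b$-flat} if
$$\|b\,\partial\varphi\|\lesssim1/T_b$$
for every box in $\Omega'$ with sides in $b\OO$. If $b$ divides $c\in\cC$, a $b$-flat set is $c$-flat.

\begin{lem}\label{many}
Suppose that, for some $\xi_0\in\widehat\OO$, there are $\gtrsim(TT_b)^{dr}$ boxes in $\Omega$ with sides in $b\OO$ and $\|b\,\partial\varphi-\xi_0\|\lesssim1/T_b$. Then $\Omega$ has a dense $b$-flat subset.
\end{lem}

\begin{proof}
A coset of $(b\OO)^r$ meets $\Omega$ in $\lesssim T_b^{dr}$ points. So there are $\gtrsim T^{dr}$ points each of which is the corner of $\gtrsim T_b^{dr}$ of the given boxes, and they occupy $\gtrsim(T/T_b)^{dr}$ cosets. Choose one such corner $x$ in each of these cosets. Let $\Omega'$ be the set of opposite vertices $x+s$ of the given boxes with these corners. It is dense.

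On the part of $\Omega'$ in one coset, $b\varphi$ is within $\lesssim1/T_b$ of a sum of functions each of which omits a variable. The operator $\partial$ kills such functions, and a box with sides in $b\OO$ lies in a single coset.
\end{proof}

The key lemma removes a factor from the modulus.

\begin{lem}\label{key}
Suppose that $\varphi$ is a Freiman homomorphism of order $r+3$ in each variable, the others being fixed. Let $b\in\cC_1\cdots\cC_{l-1}$, and let $c_1,\dots,c_{r+2}\in\cC_l$ have pairwise gcds of norm $\lesssim1$. Suppose that a dense set $\Omega'\subset\Omega$ is $bc_i$-flat for every $i$. Then $\Omega$ has a dense $b$-flat subset.
\end{lem}

\begin{proof}
Put $e_i=\prod_{j\ne i}c_j$ and $U=T_bT^{-(r+1)\theta}$. Then $U\ge T^\theta$. A \emph{frame} is a tuple
$$(x_0,\dots,x_{r+2};\,t_1,\dots,t_{r+2})\in B(2T)^{r+3}\times B(2U)^{r+2}.$$
We attach to it $s_i=be_it_i$ for $i\ge1$, and $s_0=s_1+\dots+s_{r+2}$. These lie in $B(T^{1+o(1)})$. The \emph{support} of the frame is the set of all $x_i$ and $x_i+s_i$.

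Let $H\subset B(2T)$ have density $\alpha$. We claim that a proportion at least $T^{-o(1)}\alpha^{2r+6}$ of the frames have support in $H$. Consider the map $(x,t)\mapsto(x_i-s_i(t))_i$ on $H^{r+3}\times B(U)^{r+2}$. It takes at most $T^{d(r+3)+o(1)}$ values. By Cauchy--Schwarz, at least
$$\alpha^{2r+6}\,T^{d(r+3)-o(1)}\,U^{2d(r+2)}$$
pairs $(x,t),(x',t')$ have the same image. Each pair gives a frame $(x,t'-t)$ with support in $H$, and each frame arises $O(U^{d(r+2)})$ times. This proves the claim.

Apply the claim in one coordinate after another, using Jensen's inequality each time. Since $\Omega'$ is dense, a proportion $\gtrsim1$ of the $r$-tuples of frames have the product of their supports inside $\Omega'$.

Fix such an $r$-tuple. An index $\mathbf i\in\{0,\dots,r+2\}^r$ selects a pair $(x_i,x_i+s_i)$ from each frame, and so a box in $\Omega'$. Let $\partial_{\mathbf i}$ be the value of $\partial\varphi$ on this box. In each frame we have
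$$(x_0+s_0)+\sum_{i\ge1}x_i=x_0+\sum_{i\ge1}(x_i+s_i).$$
The Freiman property in each variable therefore gives
\begin{equation}\label{expand}
\partial_{\mathbf 0}=\sum_{\mathbf i\in\{1,\dots,r+2\}^r}\partial_{\mathbf i}.
\end{equation}

An index $\mathbf i$ in this sum omits two values $j\ne j'$. All sides of its box are divisible by $bc_j$ and by $bc_{j'}$. Thus $\xi=b\,\partial_{\mathbf i}$ satisfies
$$\|c_j\xi\|,\ \|c_{j'}\xi\|\lesssim T^\theta/T_b.$$
Let $g$ be the product of all the pairwise gcds of the $c_i$. It is balanced, and $Ng\lesssim1$. Write $g=\lambda c_j+\mu c_{j'}$ in $\OO$. Reducing $\lambda$ modulo $c_{j'}$, we may assume $|\lambda|,|\mu|\lesssim T^\theta$. Hence the shortest lift $\zeta\in\R^d$ of $g\xi$ has length $\lesssim T^{2\theta}/T_b$. As $3\theta<\delta$, the vector $c_j\zeta$ has length less than $1/2$. Its length is thus equal to $\|gc_j\xi\|\lesssim T^\theta/T_b$. Dividing by $c_j$ gives $\|g\xi\|\lesssim1/T_b$.

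By \eqref{expand}, $\|gb\,\partial_{\mathbf0}\|\lesssim1/T_b$. So $b\,\partial_{\mathbf0}$ is within $\lesssim1/T_b$ of one of the $Ng$ points of $\widehat\OO$ killed by $g$. A single such point $\xi_0$ serves for a proportion $\gtrsim1$ of the $r$-tuples of frames.

It remains to count the distinct boxes of index $\mathbf0$. The value of $s_0$ determines $e_it_i$ modulo $c_i$, so it confines $t_i$ to $\lesssim1$ classes modulo $c_i$. Moreover $s_0,t_1,\dots,t_{r+1}$ determine $t_{r+2}$. The number of $t$ with a given $s_0$ is therefore
$$\lesssim(UT^{-\theta})^{d(r+1)}=U^{d(r+2)}T_b^{-d}.$$
A given pair $(x_0,s_0)$ thus occurs in a proportion $\lesssim(TT_b)^{-d}$ of the frames. We have obtained $\gtrsim(TT_b)^{dr}$ distinct boxes, with sides in $b\OO$, and Lemma \ref{many} applies.
\end{proof}

We now introduce the weight
$$\Phi(x)=\E_{c\in\cC}\,Nc\cdot\one_{c\mid x}\qquad(x\in\OO).$$
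Let $R_q(x)=\sum e(\xi x)$, summed over the $\xi\in\widehat\OO$ with annihilator $q\OO$. Then $Nc\cdot\one_{c\mid x}=\sum_{q\mid c}R_q(x)$. If $w(q)$ is the probability that $q$ divides $c\in\cC$, we get $\Phi=\sum_qw(q)R_q$. Put
$$\Psi=\sum_{Nq\le T^\delta}w(q)R_q.$$
By Lemma \ref{stock}, $w(q)\le(Nq)^{2\varepsilon-1}$. Also $|R_q(x)|\le N\gcd(q,x)$. For $x$ in $B^*=B(T)\setminus\{0\}$, the divisor bound gives
\begin{equation}\label{sup}
\Phi(x)\le T^{d(1-\delta)\varepsilon+o(1)},\qquad|\Psi(x)|\le T^{2\delta\varepsilon+o(1)}.
\end{equation}
At the origin we have
\begin{equation}\label{zero}
0\le\Psi(0)\le\Phi(0)\le T^{d(1-\delta)+o(1)}.
\end{equation}

Take a prime $p$ between $K_0T$ and $2K_0T$, with $K_0$ large in terms of $m$ and the $a_i$. Let $\Lambda=\OO/p\OO$, so that $\widehat\Lambda\subset\widehat\OO$. We regard functions supported on $B(T)$ as functions on $\Lambda$. The choice of $K_0$ ensures that the sums below are the same in $\OO$ and in $\Lambda$. By \eqref{sup}, the function
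$$f=T^{-d\varepsilon}(\Phi-\Psi)\one_{B^*}$$
takes values in $[-1,1]$.

\begin{prop}\label{uniform}
Let $K>0$. If $\varepsilon$ is small enough, then $\|f\|_{U^{m-1}}\le T^{-K\varepsilon}$ for all large $T$.
\end{prop}

\begin{proof}
We show that $\|f\|_{U^2}\lesssim T^{-\delta/2}$, and that for $1\le r\le m-3$
\begin{equation}\label{lower}
\|f\|_{U^{r+2}}\gtrsim1\ \Longrightarrow\ \|f\|_{U^{r+1}}\gtrsim1.
\end{equation}
If $\|f\|_{U^{m-1}}>T^{-K\varepsilon}$, these statements give $T^{\delta/2}\le T^{K'\varepsilon}$ with $K'$ independent of $\varepsilon$. That is false for small $\varepsilon$.

\smallskip
\emph{Step 1: the $U^2$ norm.} Consider the terms of $\Phi-\Psi$ with $Q<Nq\le2Q$, where $T^\delta\le Q\le T^{d(1-\delta)+o(1)}$. Their coefficients are $\lesssim1/Q$. The difference of two of their frequencies is killed by a balanced element $qq'$, so distinct frequencies are $\gtrsim Q^{-2/d}$ apart. A cube of side $1/T$ in $\widehat\OO$ thus contains $\lesssim1+Q^2T^{-d}$ of them.

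Cover the torus by a grid of such cubes. The maxima of $|\sum_{x\in B(T)}e(\xi x)|$ on the cubes have sum $O((T\log T)^d)$. Hence the terms considered contribute
$$\lesssim T^d(Q^{-1}+QT^{-d})\lesssim T^{d-\delta}$$
to $\sum_{x\in B(T)}(\Phi-\Psi)(x)e(\xi x)$, for any $\xi$. Sum over dyadic $Q$, remove $x=0$ by \eqref{zero}, and apply \eqref{U2}.

\smallskip
\emph{Step 2: frequencies.} Assume $\|f\|_{U^{r+2}}\gtrsim1$. We have $\|f\|_{U^{r+2}}^{2^{r+2}}=\E_{h\in\Lambda^r}\|\Delta_hf\|_{U^2}^4$. By \eqref{U2} there are a dense set $\Omega\subset B(2T)^r$ and a map $\varphi:\Omega\to\widehat\Lambda$ with
\begin{equation}\label{large}
|\E_{x\in\Lambda}\Delta_hf(x)e(\varphi(h)x)|\gtrsim1\qquad(h\in\Omega).
\end{equation}
For each coordinate direction in turn, discard the lines on which $\Omega$ has less than half its average density, and apply Lemma \ref{freiman} on the others. There $g$ is the derivative of $f$ in the $r-1$ fixed variables. The set $\Omega$ stays dense, and $\varphi$ becomes a Freiman homomorphism of order $r+3$ in each variable.

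\smallskip
\emph{Step 3: flatness for large moduli.} We prove that, for a proportion $\gtrsim1$ of the $c\in\cC$, the set $\Omega$ has a dense $c$-flat subset. Put
$$D(x)=\one_{B(T)}(x)\sum_{h\in\Omega}\tau(h)\,e(\varphi(h)x)\prod_{\omega\in\{0,1\}^r\setminus\{0\}}f(x+\omega\cdot h).$$
By \eqref{large}, for suitable $\tau(h)$ of modulus $1$ we have $\sum_xf(x)D(x)\gtrsim T^{d(r+1)}$. By \eqref{zero} and $|D|\ll T^{dr}$, the same bound holds for $|\sum_x(\Phi-\Psi)(x)D(x)|$. Now
$$\Phi-\Psi=\E_{c\in\cC}\sum_{q\mid c,\ Nq>T^\delta}R_q,\qquad R_q(x)=\sum_{b\mid q}\pm Nb\cdot\one_{b\mid x}.$$
Each $c$ has $T^{o(1)}$ divisors, and trivially $Nb\,|\sum_{x\in b\OO}D(x)|\lesssim T^{d(r+1)}$. So a proportion $\gtrsim1$ of the $c\in\cC$ have a divisor $b$ with
\begin{equation}\label{prog}
\Big|\sum_{x\in b\OO}D(x)\Big|\gtrsim T_b^d\,T^{dr}.
\end{equation}
It suffices to find a dense $b$-flat subset for each such $b$.

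In the double sum \eqref{prog}, replace $(x,h)$ by $(x+z_1+\dots+z_r,\,h-z)$ and average over $z\in(bB(T_b))^r$. We may then restrict to $x\in b\OO\cap B(T')$ and $h\in B(T')^r$, for a suitable $T'=T^{1+o(1)}$. The factor of index $\omega$ is now independent of $z_l$ whenever $\omega_l=1$. Inequality \eqref{box} in $z$, and H\"older's inequality in $(x,h)$, remove all these factors. We obtain
$$1\lesssim\E_{h,z^0,z^1}\prod_\eta\one_\Omega(h-z^\eta)\ \Big|\E_x\,e(\partial\varphi\cdot x)\prod_\eta\one_{B(T)}\Big(x+\sum_lz_l^{\eta_l}\Big)\Big|,$$
where $\partial\varphi$ is taken on the box $(h-z^\eta)_\eta$.

Write $x=by$. Then $y$ runs over the lattice points of a convex set of diameter $\lesssim T_b$. Summing geometric series along a coordinate direction, we see that the inner average is $\lesssim(T_b\|b\,\partial\varphi\|)^{-1}$. Hence a proportion $\gtrsim1$ of the triples $(h,z^0,z^1)$ give a box in $\Omega$ with $\|b\,\partial\varphi\|\lesssim1/T_b$. Each box comes from $O(T_b^{dr})$ triples, so Lemma \ref{many} applies.

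\smallskip
\emph{Step 4: descent.} Let $(\mathrm H_l)$ be the statement that $\Omega$ has a dense $b$-flat subset for a proportion $\gtrsim1$ of the $b\in\cC_1\cdots\cC_l$. Step 3 is $(\mathrm H_J)$.

Assume $(\mathrm H_l)$, with $l\ge1$. For a proportion $\gtrsim1$ of the $b\in\cC_1\cdots\cC_{l-1}$, there is a dense $bc$-flat set $\Omega_c$ for a proportion $\gtrsim1$ of the $c\in\cC_l$. Fix such a $b$, and put $\Omega_c=\emptyset$ for the other $c$. By H\"older's inequality,
$$\E_{c_1,\dots,c_{r+2}}\#(\Omega_{c_1}\cap\dots\cap\Omega_{c_{r+2}})=\sum_{h\in\Omega}\big(\E_c\one_{\Omega_c}(h)\big)^{r+2}\gtrsim T^{dr}.$$
The intersection is therefore dense for a proportion at least $T^{-K_1\varepsilon}$ of the tuples, for some constant $K_1>0$. By Lemma \ref{stock}(iii), one of these tuples has all its pairwise gcds of norm at most $T^{4K_1\varepsilon}$. Lemma \ref{key} gives $(\mathrm H_{l-1})$. After $J$ steps we have a dense $1$-flat set $\Omega'\subset\Omega$.

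\smallskip
\emph{Step 5: conclusion.} By \eqref{box}, $\Omega'$ contains $\gtrsim T^{2dr}$ boxes. On each of them $\partial\varphi$ lies in $\widehat\Lambda$ and $\|\partial\varphi\|\lesssim1/T$, which leaves $\lesssim1$ possible values. Fix a corner and a value shared by $\gtrsim T^{dr}$ boxes. On the dense set of opposite vertices we then have $\varphi=\varphi_1+\dots+\varphi_r$, with $\varphi_l$ independent of $h_l$. Extend each $\varphi_l$ to a map $\Lambda^r\to\widehat\Lambda$ independent of $h_l$. By \eqref{large},
\begin{align*}
1&\lesssim\E_{h\in\Lambda^r}\Big|\E_x\Delta_hf(x)\,e\Big(\sum_l\varphi_l(h)x\Big)\Big|^2
=\E_{y,x}\,\E_h\,\Delta_h\Delta_yf(x)\prod_le(\varphi_l(h)y)\\
&\le\E_y\|\Delta_yf\|_{U^r}\le\|f\|_{U^{r+1}}^2.
\end{align*}
Here we used \eqref{vN}: for fixed $x,y$, every factor other than $\Delta_yf(x+h_1+\dots+h_r)$ omits some $h_l$. This proves \eqref{lower}.
\end{proof}

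\begin{proof}[Proof of Theorem \ref{friable}]
Let $\Phi_i,\Psi_i,f_i$ be the functions attached to $\cC^{(i)}$. Let $\mathcal B$ be the set of $(u,v)\in\OO^2$ with all $L_i(u,v)$ in $B(T)$. It consists of the $\asymp T^{2d}$ lattice points of a convex body of diameter $O(T)$. Let $\mathcal B^*$ be the subset where no $L_i$ vanishes.

Expand $\prod_i\Psi_i(L_i(u,v))$ in characters of $\OO^2$. The coefficients are nonnegative, with sum $\lesssim T^{m\delta}=T^{1/4}$. The term with all $q_i=1$ equals $1$. In every other term the character is nontrivial, because the $q_i$ are pairwise coprime and the $L_i:\OO^2\to\OO$ are surjective. Its order is at most $T^{1/4}$, so its sum over $\mathcal B$ is $O(T^{2d-3/4})$. The $O(T^d)$ points of $\mathcal B\setminus\mathcal B^*$ contribute $\lesssim T^{d+1/4}$. Hence
\begin{equation}\label{count}
\sum_{(u,v)\in\mathcal B^*}\prod_i\Psi_i(L_i(u,v))=(1+o(1))\,\#\mathcal B.
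\end{equation}

Fix $i$. For large $p$, the differences of the $a_j$ are units of the ring $\Lambda$. For $j\ne i$ there is thus a vector $\mathbf e_j\in\Lambda^2$ with $L_j(\mathbf e_j)=0$ and $L_i(\mathbf e_j)=1$, and any two of these form a basis. Substituting $(u,v)=\sum_{j\ne i}z_j\mathbf e_j$ and using \eqref{vN}, we get
$$\Big|\E_{u,v\in\Lambda}\,f_i(L_i(u,v))\prod_{j\ne i}g_j(L_j(u,v))\Big|\le\|f_i\|_{U^{m-1}}$$
whenever $|g_j|\le1$. By \eqref{sup} and Proposition \ref{uniform} with $K=md+1$, replacing the $\Psi_i$ by the $\Phi_i$ one at a time changes \eqref{count} by $O(T^{2d-\varepsilon})$.

Since $Nc\lesssim\#\cC^{(i)}$ for $c\in\cC^{(i)}$, there are therefore $\gtrsim T^{2d}$ tuples $(u,v,c_1,\dots,c_m)$ with $(u,v)\in\mathcal B^*$, $c_i\in\cC^{(i)}$ and $c_i\mid L_i(u,v)$. The quotients $\gamma_i=L_i(u,v)/c_i$ are nonzero elements of $B(T^{\delta+o(1)})$. So $(\gamma_1,\dots,\gamma_m)$ takes at most $T^{d/4+o(1)}$ values, and one value occurs for at least $T$ tuples. These tuples have distinct pairs $(u,v)$.
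\end{proof}

\section{Growth of the rank}\label{growth}

We can now prove the main result.

\begin{theo}\label{main}
Let $A$ be an abelian variety over a number field $k$. Let $C\to\PP^1_{\bar k}$ be a connected Galois cover of smooth projective curves, with nilpotent group $G$. Suppose that there is a nonconstant morphism $\psi:C\to A_{\bar k}$. Then there are $\kappa>0$ and a finite extension $k'/k$ with the following property. For every large $n$ there is a Galois extension $L/k'$ such that:

(i) $\Gal(L/k')$ embeds in a power of $G$;

(ii) $[L:k]\le n$;

(iii) $\rk A(L)\ge\exp((\log n)^\kappa)$.
\end{theo}

\begin{proof}
After a finite extension of $k$, which will be $k'$, we may assume that $C$, $\psi$ and the action of $G$ are defined over $k$, and that $k$ contains the roots of unity of order $\#G$. We may also assume, after rescaling the coordinate $t=u/v$, that the branch points are among the zeros of forms $L_1,\dots,L_m$ as in \S\ref{values}.

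The group $G$ acts on $V=A(k(C))\otimes\Q$, and $V^G=A(k(t))\otimes\Q=A(k)\otimes\Q$. No nonzero multiple of $\psi$ is constant; this is the generic point argument of \cite[Lemme~3.1]{CT}. So $V\ne V^G$, and $V$ contains a nontrivial irreducible $\Q[G]$-module $W$. Replace $\psi$ by a morphism whose class is a nonzero element of $W$. It is again nonconstant.

Apply Theorem \ref{friable}, and write $L_i(u,v)=\gamma_ic_i$ for the pairs it provides. Any two of the $c_i$ determine $(u,v)$. The ratio $t=u/v=\gamma_1c_1/(\gamma_mc_m)$ determines $c_1$ and $c_m$. Hence these ratios form a set $\cT$ of at least $T$ elements, none of which is a branch point. For $t\in\cT$ choose $z_t\in C(\bar k)$ above $t$, and define
$$\rho_t:\Gal(\bar k/k)\to G,\qquad\sigma(z_t)=\rho_t(\sigma)^{-1}z_t.$$
Let $L$ be the field cut out by all the $\rho_t$. It satisfies (i).

\smallskip
\emph{The degree.} Let $S$ consist of the primes in the stocks and those dividing $\gamma_1\cdots\gamma_m$. Then $\#S\ll Y/\log Y+\log T$, and all the $t-a_i$ are $S$-units. For some fixed integer $M\ge1$, the cover extends to an \'etale $G$-torsor over $\operatorname{Spec}\OO[1/M][t,\prod(t-a_i)^{-1}]$. So $L/k$ is unramified at the finite primes outside $S$ which do not divide $M$.

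By Kummer theory and the unit theorem, for each prime $\ell\mid\#G$ the maximal elementary abelian $\ell$-quotient of $\Gal(L/k)$ has rank at most $\#S+O(1)\le Y$. This group is nilpotent, so it is generated by at most $Y$ elements. The $j$-th quotient of its lower central series is then generated by at most $Y^j$ commutators, and is killed by $\#G$. If $\nu$ is the nilpotency class of $G$, we obtain
\begin{equation}\label{degree}
\log[L:k]\ll Y^\nu=(\log T)^{\nu/\varepsilon}.
\end{equation}

\smallskip
\emph{The homomorphisms $\rho_t$.} A quotient of $G$ of prime order $\ell$ corresponds to a geometrically connected cover
$$y^\ell=g(t),\qquad g=b\prod_{i=1}^mL_i^{e_i},\quad b\in k^\times,\quad\sum e_i=0.$$
At least two of the $e_i$ are prime to $\ell$. Let $i$ be such an index and let $t\in\cT$. The element $c_i$ is squarefree and $Nc_i>N(\gamma_1\cdots\gamma_m)$. So some prime $\pi\mid c_i$ divides no $\gamma_j$. It divides no other $c_j$, and for large $T$ the constant $b$ is a unit at $\pi$. Thus $g(t)$ has valuation $e_i$ at $\pi$, and is not an $\ell$-th power. Every maximal subgroup of a finite nilpotent group is normal of prime index. It follows that $\rho_t$ is surjective.

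Moreover the class of $g(t)$ in $k^\times/k^{\times\ell}$ determines that of $\prod c_i^{e_i}$. It therefore determines two of the $c_i$, and hence $t$. For a fixed $g$, these classes are pairwise distinct.

\smallskip
\emph{The rank.} Evaluation at $z_t$ is a linear map $W\to A(L)\otimes\Q$. It is Galois equivariant when $\Gal(\bar k/k)$ acts on $W$ through $\rho_t$. This representation $W_t$ is irreducible, so the map is injective unless $\psi(z_t)$ is torsion. By Northcott's theorem $A$ has finitely many torsion points of degree at most $\#G$ over $k$, and $\psi$ has finite fibres. So $W_t$ embeds in $A(L)\otimes\Q$ for all but $O(1)$ values of $t$.

The image of $G$ in $\operatorname{GL}(W)$ is nontrivial and nilpotent. Choose a quotient of it of prime order $\ell$, with function $g$ as above. The field cut out by $W_t$ has degree at most $\#G$ and contains $g(t)^{1/\ell}$. By Kummer theory, at most $\#G$ classes of $k^\times/k^{\times\ell}$ become trivial in that field. So each isomorphism class occurs at most $\#G$ times among the $W_t$. Pairwise nonisomorphic irreducible submodules have a direct sum, whence
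\begin{equation}\label{rank}
\rk A(L)\ge\frac{T-O(1)}{\#G}.
\end{equation}

Given $n$, take for $\log T$ a small fixed multiple of $(\log n)^{\varepsilon/\nu}$. Then \eqref{degree} and \eqref{rank} give (ii) and (iii) for any $\kappa<\varepsilon/\nu$.
\end{proof}

\begin{remas}\label{earlier}
(i) Harris \cite{Hs} obtained systematic rank growth in towers for quotients of modular Jacobians. For elliptic curves over $\Q$, Heegner points give growth linear in the degree; see \cite{Co} and \cite[\S12]{PPVW}.

(ii) Rosen and Wong \cite{RW} specialized cyclic covers of the line to obtain infinite rank over infinite abelian extensions. Im and Larsen \cite{IL} controlled the classes of the $t-a_i$ modulo powers by means of the Hales--Jewett theorem, in order to find points on such covers over fields with finitely generated Galois group. Theorem \ref{friable} plays a similar part here, in quantitative form.

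(iii) With $s=Y$, Theorem \ref{friable} gives a set $S$ of at most $s$ primes and $\exp(s^\varepsilon)$ points which are $S$-integral on the complement of $m$ given points of $\PP^1$. For $\{0,1,\infty\}$ over $\Q$ this is known with far better exponents: any exponent below $1/2$ by \cite{EST}, and below $2-\sqrt2$ by \cite{KS}. The sets $\cC(\cP,\beta)$ are those of \cite{KS}.

(iv) Harper \cite{Hp} counted the solutions of $a+b=c$ in $(\log T)^K$-friable integers up to $T$. Matthiesen and Wang \cite{MW} proved orthogonality to nilsequences in that range, and counted solutions of general linear systems for a much larger friability parameter. We need any number of forms, over a number field, with primes of polylogarithmic size. Allowing the cofactors $\gamma_i$ lets us avoid both the inverse theorem for the Gowers norms and zero density estimates for $L$-functions.
\end{remas}

\section{Applications}

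A curve generates its Jacobian, so it maps nontrivially to every nonzero quotient. Theorem \ref{A}(b) thus follows from Theorem \ref{main}. For a hyperelliptic curve the field $L$ is multiquadratic over $k'$. Theorem \ref{A}(a) follows from Theorem \ref{main} and the next statement, which is a consequence of known results on Prym varieties.

\begin{prop}
Let $A$ be an abelian variety of dimension $1$, $2$ or $3$ over $\bar\Q$. There is a nonconstant morphism to $A$ from a Galois cover of $\PP^1$ whose group is a $2$-group.
\end{prop}

\begin{proof}
We may replace $A$ by an isogenous variety. In dimension at most $2$, it is then a product of elliptic curves or the Jacobian of a curve of genus $2$, and a double cover of $\PP^1$ will do.

In dimension $3$, we may assume that $A$ has a polarization of type $(1,1,2)$. The moduli space of such threefolds is irreducible. By Marcucci and Naranjo \cite{MN}, its general member is the Prym variety of a double cover $D\to E$ of an elliptic curve, branched at six points. So there is an abelian scheme $\mathcal A$ over a discrete valuation ring $R$, local ring of a curve over $\bar\Q$, with special fibre $A$ and geometric generic fibre such a Prym variety.

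Let $K$ be the fraction field of $R$, and $C$ the Galois closure of the tower of double covers $D\to E\to\PP^1$. Its group $G$ has order dividing $8$. After a finite extension of $K$, this cover and a nonconstant map $C\to\mathcal A_K$ are defined over $K$.

The closure of the image of $C$ in $\mathcal A$ has a special fibre of dimension one. Normalize this closure in $K(C)$ and take a component of the special fibre. We get a discrete valuation of $K(C)$ whose residue field $F$ is a finite extension of the function field of a curve in $A$. Let $F_0$ be the residue field of its restriction to $K(t)$. Then $F/F_0$ is Galois, with group a subquotient of $G$. The ruled residue theorem \cite{O} says that the residue field of a valuation of $K(t)$ is either algebraic over that of $K$, or rational over a finite extension of it. Since $F_0$ is transcendental over $\bar\Q$, it is a rational function field. The curve with function field $F$ has the required property.
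\end{proof}

\section{Appendix: Explicit exponents for elliptic curves}

We prove Theorem \ref{B}, without using \S\ref{values}. Write $E$ as $y^2=P(x)$, with $P\in\OO[x]$ monic and separable of degree $3$. Choose $\varepsilon>\kappa$, with $\varepsilon<2-\sqrt3$ if $P$ splits over $k$, and $\varepsilon<1/13$ otherwise. Take $Y=s$, so that $T=\exp(s^\varepsilon)$, and put $X=T^d$.

\begin{prop}\label{classes}
There is $\mu>0$ such that, for large $T$, some subgroup of $k^\times/k^{\times2}$ with at most $s$ generators contains $X^\mu$ distinct classes of nonzero values $P(t)$, $t\in k$.
\end{prop}

This implies Theorem \ref{B}. Enlarge the subgroup to one of order $2^s$, and let $L$ be the corresponding multiquadratic extension. The points $(t,\sqrt{P(t)})$ belong to distinct eigenspaces of $\Gal(L/k)$ in $E(L)\otimes\Q$. By Northcott's theorem only $O(1)$ of them are torsion. Finally $X^\mu-O(1)\ge\exp(s^\kappa)$ for large $s$.

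\begin{proof}
Take disjoint stocks $\cP,\cP'$ of primes which split completely in the splitting field of $P$. Put $\cV=\cC(\cP,1)$ and $\cQ=\cC(\cP',\beta)$, with $\beta$ to be chosen. The subgroup will be generated by $\cP$, $\cP'$ and one more element.

\smallskip
\emph{The split case.} We adapt the proof of \cite[Theorem~1]{KS}. We may assume $P(x)=x(x-a)(x-b)$. Modulo squares,
$$P(au/v)\equiv uv(u-v)(au-bv).$$
Since $\varepsilon<2-\sqrt3$, we can choose $\beta$ with $2\varepsilon/(1-\varepsilon)<\beta<1-\varepsilon$. For $q\in\cQ$ we then have $Nq=o(\#\cV)$. By Cauchy--Schwarz, at least $(\#\cV)^2/Nq$ pairs $(u,v)\in\cV^2$ satisfy $u\equiv v\bmod q$. At most $2\#\cV$ of them have $u=v$ or $au=bv$, and we discard these. There remain at least $X^{2-2\varepsilon-\beta\varepsilon-o(1)}$ triples $(u,v,q)$.

The pair $(\gamma,\gamma')=((u-v)/q,\,au-bv)$ takes at most $X^{2-\beta+o(1)}$ values. So one value occurs at least $X^{\beta(1-\varepsilon)-2\varepsilon-o(1)}$ times, and this exponent is positive. For these triples, the square class of $uvq\gamma\gamma'$ determines $q$, and $q$ determines $(u,v)$ because $a\ne b$. The classes are therefore distinct.

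\smallskip
\emph{The nonsplit case.} Let $g\in\OO[x]$ be the monic irreducible factor of $P$ of degree at least $2$, and $g(\cdot,\cdot)$ its homogenization. Take $\beta=7/6$. Since $\varepsilon<1/13$, there is $\mu>0$ with
\begin{equation}\label{QV}
\#\cQ\cdot\#\cV\ge X^{2+2\mu}.
\end{equation}
For each $q\in\cQ$ choose a root $z_q\in\OO$ of $g$ modulo $q$. We count triples $(u,v,q)\in B(T)\times\cV\times\cQ$ with $u\equiv z_qv\bmod q$.

Let $W:k\otimes\R\to[0,1]$ be smooth, nonzero and supported in the unit ball. Put
$$\widehat W(\xi)=\sum_{u\in\OO}W(u/T)e(\xi u),\qquad\Sigma(\xi)=\sum_{v\in\cV}e(-\xi v).$$
Then $\widehat W(0)\asymp X$ and $\widehat W(\xi)\ll_KX(1+T\|\xi\|)^{-K}$ for every $K$. Orthogonality gives
\begin{equation}\label{poisson}
\sum_{q\in\cQ}Nq\sum_{v\in\cV}\ \sum_{u\equiv z_qv\ (q)}W(u/T)=\sum_{q\in\cQ}\ \sum_{q\xi=0}\widehat W(\xi)\,\Sigma(z_q\xi).
\end{equation}
The terms $\xi=0$ contribute $\asymp X\,\#\cQ\,\#\cV$. Use the trace to identify $\widehat\OO$ with $(k\otimes\R)/\mathfrak d^{-1}$, where $\mathfrak d$ is the different. Up to an error $O(1)$, the other terms may be restricted to $\xi=h/q$, with $h\in\mathfrak d^{-1}$ and $0<|h|\le T^{1/6+o(1)}$.

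We claim that $z_qh/q$ is within $1/T$ of a given $\xi_0$ for at most $X^{5/6+o(1)}$ such pairs $(q,h)$. By Dirichlet's principle there is a nonzero $b\in B(2T^{1/2})$ with $\|b\xi_0\|\ll T^{-1/2}$. For a pair as in the claim we get $\|bz_qh/q\|\ll T^{-1/2}$. So there is $h'\in\mathfrak d^{-1}$ with
$$h'\equiv z_qbh\bmod q\mathfrak d^{-1},\qquad|h'|\le T^{2/3+o(1)}.$$
Fix an integer $M\ge1$ with $M\mathfrak d^{-1}\subset\OO$. Then $q$ divides $g(Mh',Mbh)$, which is nonzero since $g$ has no root in $k$. There are at most $X^{5/6+o(1)}$ pairs $(h,h')$, and the divisor bound proves the claim.

The large sieve inequality \cite{Hu} bounds the sum of $|\Sigma|^2$ over a $1/T$-separated subset of $\widehat\OO$ by $X^{1+o(1)}\#\cV$. By the claim, the points $z_qh/q$, with multiplicity, can be divided among $X^{5/6+o(1)}$ such subsets. By Cauchy--Schwarz,
$$\sum_{q,h}|\Sigma(z_qh/q)|\le\big(X^{1/6}\#\cQ\big)^{1/2}\big(X^{11/6}\#\cV\big)^{1/2}X^{o(1)}.$$
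This is $o(\#\cQ\,\#\cV)$ by \eqref{QV}. So the terms $\xi=0$ dominate \eqref{poisson}, and there are at least $X^{11/6+2\mu-o(1)}$ triples.

For each triple, $\gamma=v^3P(u/v)/q$ lies in $B(T^{11/6+o(1)})$. It is nonzero. Otherwise $u=av$ for a root $a\in\OO$ of $P$. As $q$ is prime to $v$, this would give $a\equiv z_q\bmod q$, and $q$ would divide the fixed nonzero number $g(a)$.

One value of $\gamma$ therefore occurs for at least $X^{2\mu-o(1)}$ triples. For these, $P(u/v)$ has the square class of $vq\gamma$. That class determines $(v,q)$, and $(v,q)$ leaves at most three values of $u$. We obtain at least $X^\mu$ distinct classes.
\end{proof}

\end{document}
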